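\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\partial M}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\te}{\tilde\eta}
\newcommand{\tx}{\tilde\xi}
\newcommand{\vis}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\title[Scattering rigidity for the Einstein--Euler equations]{Local and global scattering rigidity for smooth solutions of the Einstein--Euler equations}
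\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lorentzian scattering rigidity problem for smooth solutions of the Einstein equations with dust, or with a perfect fluid in which sound is slower than light. We prove that the scattering relation of light rays, together with the induced metric and the mean curvature of a timelike boundary, determines the metric up to an isometry near every strictly null-convex boundary point. It therefore determines the density, the pressure and the velocity of the matter. Under a convex foliation condition the result is global. No analyticity, symmetry or smallness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Lorentzian manifold of dimension $1+n$, $n\ge3$, with a timelike boundary. A light ray sent into $M$ is bent and delayed by the gravitational field. The scattering relation $\mathcal S$ records where, and with which velocity, the ray returns to $\bo$, see Definition~\ref{def_S}. The scattering rigidity problem asks whether $\mathcal S$ determines $g$. In physical terms: does gravitational lensing, observed on the boundary of a region, determine the spacetime inside and the matter that fills it? We prove that it does for smooth solutions of the Einstein equations with dust or a perfect fluid. The result is local near a strictly null-convex boundary point, and global under a foliation condition. The two metrics that we compare need not be close to each other or to a model.

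The main obstacle is already present in the linearized problem, which is the inversion of the light ray transform \cite{S24}. This transform recovers spacelike singularities, but it is smoothing at the timelike ones \cite{LOSU18,LOSU20}, and its inversion is not H\"older stable \cite{BMO}. Timelike singularities describe disturbances that travel faster than light. One may therefore hope that they cause no trouble for metrics that obey the laws of relativity. Vasy and Wang \cite{VW}, see also \cite{W}, confirmed this in a linear scalar model, by stably recovering solutions of wave equations from their light ray transform. Here we treat the nonlinear problem for the metric itself.

The starting point of this work is the paper \cite{S25} by Stefanov. It shows that $\mathcal S$ determines the jet of $g$ at a strictly convex boundary point up to a diffeomorphism and a conformal factor, and deduces local rigidity of real analytic metrics. Yi and Zhang \cite{YZ} proved global rigidity of analytic metrics, using also timelike geodesics close to the light cone. Support theorems for the light ray transform of analytic metrics are in \cite{S17}. Stationary metrics were treated in \cite{S24} by a reduction to magnetic systems. Paternain and Woolgar \cite{PW} characterized anti-de Sitter space by the travel times of light, under stationarity or, in low dimensions, the null energy condition. Smooth time-dependent metrics have been recovered from richer data, such as the Dirichlet-to-Neumann map \cite{ORS} or the response of the nonlinear Einstein equations to sources \cite{KLOU}. The Riemannian counterpart of our results, which needs no field equation, is the theorem of Stefanov, Uhlmann and Vasy \cite{SUV21}, built on \cite{UV,SUV18}.

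In vacuum, the jet of the metric on a strictly null-convex boundary determines the metric nearby, by unique continuation \cite{A}, see also \cite{B,IK}. With matter this is false. By Birkhoff's theorem, spherical dust clouds of equal mass have the same exterior, whatever their density profiles are. The light rays that cross the matter must be used.

\textbf{Description of the approach.}
We estimate the difference $h$ of the two metrics with the weight $e^{-\tau r}$, $\tau\to\infty$, where $r$ is the distance to a convex hypersurface. The frequencies split into two sets. In the first one, which contains those with a spacelike tangential part, short light rays determine $h$ up to a potential tensor and a multiple of $g$. The algebraic form of the stress-energy tensor then determines that multiple. This part adapts the idea of the artificial boundary and the rescaled tensors of \cite{UV,SUV18}. In the second set the rays give no information, but the tangential part of the frequency is nearly causal. Since the matter propagates slower than light, it satisfies a positive energy estimate there. We couple this estimate to the wave-transport system for the curvature, known from \cite{A,B,IK}.

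The linear estimate obtained in this way loses derivatives and powers of $\tau$. The nonlinear errors, however, are quadratic in $h$. They can be bounded by the weighted norm of $h$ with a \emph{smaller} $\tau$, raised to a power greater than one, and an iteration in $\tau$ absorbs all the losses. The use of interpolation to offset a loss of derivatives against a quadratic remainder comes from \cite{SU09}.

\section{Main results}

All manifolds and metrics are $C^\infty$, and the signature is $(-,+,\dots,+)$.

\begin{definition}\label{def_S}
Let $v$ be a null vector at $x\in\bo$ pointing strictly into $M$. If the geodesic $\gamma_{x,v}$ returns to $\bo$, we set $\mathcal S(x,v)=(\gamma_{x,v}(s),\dot\gamma_{x,v}(s))$, where $s>0$ is the time of the first return.
\end{definition}

Suppose that $(M,g)$ and $(\hat M,\hat g)$ have the same boundary and induce the same metric on it. We identify their tangent spaces along $\bo$ by the identity on $T\bo$ and by matching the inner unit normals. This gives a meaning to the equality $\hat{\mathcal S}=\mathcal S$, which includes the equality of the domains. It is equivalent to the equality of the projected relations used in \cite{S25}.

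\begin{definition}\label{def_convex}
Let $M=\{F\ge0\}$ near $x_0\in\bo$, with $\d F(x_0)\ne0$. The boundary is strictly null-convex at $x_0$ if $\nabla^2F(v,v)<0$ for all null vectors $0\ne v\in T_{x_0}\bo$.
\end{definition}

Let $G(g)$ be the Einstein tensor. We consider the equations
\begin{equation}\label{E}
G(g)+\Lambda g=T,\qquad T=(\rho+p)\,u\otimes u+p\,g ,
\end{equation}
where the density $\rho$ and the pressure $p$ are smooth functions, and $u$ is a smooth unit timelike vector field, which needs to be defined only locally. A \emph{matter model} consists of the constant $\Lambda$ and one of the following two laws.
\begin{itemize}
\item[(D)] \emph{Dust}: $p=0$ and $\nabla_uu=0$. The density may vanish on an arbitrary set. This includes vacuum, and smooth dust clouds surrounded by vacuum.
\item[(F)] \emph{Fluid}: $\rho+p>0$ and $u(p)=c(\rho,p)^2u(\rho)$. The speed of sound $c$ is a given smooth function on an open set of states $(\rho,p)$, with $0<c<1$.
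\end{itemize}
The law (F) covers barotropic fluids $p=p(\rho)$ with $0<p'<1$, radiation among them, and adiabatic fluids with variable entropy. The flow may have vorticity, and it may be tangent to $\bo$. The Euler equations $\Div T=0$ follow from \eqref{E}.

Our first result is local.

\begin{theorem}[Local rigidity]\label{thm_local}
Let $g$ and $\hat g$ solve \eqref{E} near $x_0\in\bo$ with the same matter model. Assume that $\bo$ has the same induced metric and the same mean curvature for $g$ and $\hat g$, and that it is strictly null-convex at $x_0$ for both. Assume that $\hat{\mathcal S}=\mathcal S$ in a neighborhood of the non-zero null vectors of $T_{x_0}\bo$. Then
\[
g=\Psi^*\hat g\quad\text{near $x_0$}
\]
for a local diffeomorphism $\Psi$ that fixes $\bo$ pointwise. In particular, $\rho=\Psi^*\hat\rho$, $p=\Psi^*\hat p$, and $u=\pm\Psi^*\hat u$ wherever $\rho+p\ne0$.
\end{theorem}

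Light rays do not see conformal factors, and all spatially flat Friedmann metrics are conformally flat. Thus some normalization on $\bo$ is needed to obtain an isometry. The assumption on the mean curvature can be dropped if there is no matter on $\bo$, see Lemma~\ref{lemma_jet}.

\begin{definition}\label{def_fol}
An open set $\Omega\subset M$ is convexly foliated if $\Omega=\{\varphi>0\}$ for some $\varphi\in C^\infty(M)$ such that
\begin{itemize}
\item[(a)] $\{\varphi\ge t\}$ is compact for every $t>0$;
\item[(b)] on $\Omega$, $\d\varphi$ is non-zero and spacelike, and $\nabla^2\varphi(v,v)>0$ for all null $v\ne0$ with $\d\varphi(v)=0$.
\end{itemize}
\end{definition}

\begin{theorem}[Global rigidity]\label{thm_global}
Let $(M,g)$ and $(\hat M,\hat g)$ solve \eqref{E} with the same matter model. Assume that they have a common boundary, strictly null-convex for both metrics, with the same induced metric and mean curvature, and that $\hat{\mathcal S}=\mathcal S$. Let $\Omega$ be the union of the convexly foliated subsets of $(M,g)$. Then there is an isometric embedding $\Psi:\Omega\to\hat M$ equal to the identity on $\Omega\cap\bo$, and it matches the density, the pressure and the velocity as in Theorem~\ref{thm_local}.

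If $\Omega=M$, and every interior point of $\hat M$ lies on a null geodesic joining two boundary points, then $\Psi$ is an isometry of $M$ onto $\hat M$.
\end{theorem}

The foliation condition is imposed on one of the metrics only. It is conformally invariant. For an example, let $g=-\d t^2+k$ on $M=\R\times N$, where $(N,k)$ is compact and has a strictly convex function $\phi>0$ without critical points. For small $a>0$, the functions $\varphi=\phi-a(t-t_0)^2$, $t_0\in\R$, show that $\Omega=M$. The same functions work for all metrics uniformly $C^1$ close to a metric of this form. We do not treat regions without a convex foliation, or fluids with positive pressure that border on vacuum.

\section{Preliminary results}

Given a collection $v$ of functions, $\DD^k(v)$ stands for the result of applying to $v$ some linear differential operator of order at most $k$. Its coefficients are smooth, and they may depend on both solutions. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$.

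\subsection{The difference of two stress-energy tensors}
Choose orthonormal frames $e_a$ for $g$ and $\hat e_a$ for $\hat g$, and regard $u,T$ and $\hat u,\hat T$ as arrays of components in the respective frames. Choose the signs so that $u^0>0$ and $\hat u^0>0$. We denote by $\delta$ the difference between a quantity with a hat and the same one without it. With $g_0=\langle\cdot,\cdot\rangle$ the Minkowski form, we have the identity
\begin{equation}\label{B}
\delta T=Bm:=\delta p\,g_0+\alpha\,u\otimes u+q\odot(u+\hat u),\qquad m=(\delta p,\alpha,q),
\end{equation}
where $\alpha=\delta(\rho+p)$ and $q=(\hat\rho+\hat p)(\hat u-u)$. We view $B$ as a linear map on the triples $m$ with $\langle q,u+\hat u\rangle=0$. These triples form a smooth bundle, trivialized by $\delta p,\alpha,q^1,\dots,q^n$.

\begin{lemma}\label{lemma_alg}
The map $B$ is injective. Moreover, let $\zeta$ be a complex covector that is not a complex multiple of a real causal one. If $f$ and $m$ are complex and
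\[
f\big(\zeta\otimes\zeta-\langle\zeta,\zeta\rangle g_0\big)=Bm,
\]
then $f=0$ and $m=0$.
\end{lemma}

\begin{proof}
Restrict the equation to the spacelike space $H=u^\perp\cap\hat u^\perp$, whose dimension is at least $n-1\ge2$. We get $f\zeta\otimes\zeta=(f\langle\zeta,\zeta\rangle+\delta p)g_0$ on $H$. By comparing ranks, both sides vanish there. The equation becomes
\[
f\zeta\otimes\zeta=\alpha\,u\otimes u+q\odot(u+\hat u).
\]
If $f=0$, then $\delta p=0$, the trace gives $\alpha=0$, and then $q=0$. If $f\ne0$, then $\zeta|_H=0$, so $\zeta$ and $q$ lie in the span of $u$ and $\hat u$. This is excluded when $\hat u=u$. Otherwise $q=\beta(\hat u-u)$ for some $\beta$, and $f\zeta\otimes\zeta=(\alpha-\beta)u\otimes u+\beta\hat u\otimes\hat u$. The left side has rank one, so $\zeta$ is a multiple of $u$ or of $\hat u$, which is excluded as well.
\end{proof}

In particular, $T$ determines $p$, $\rho$, and also $\pm u$ where $\rho+p\ne0$. The statements about the matter in our theorems thus follow from those about the metric.

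\subsection{The jet at the boundary}
We use the following result \cite[Theorem~2.1]{S25}. Suppose that $g$ and $\hat g$ induce the same metric on $\bo$, that $\bo$ is strictly convex in one null direction at $x_0$, and that $\hat{\mathcal S}=\mathcal S$ near that direction. Then, after a pullback of $\hat g$ by a local diffeomorphism fixing $\bo$ pointwise, we have $\hat g=e^{2f}g$ to infinite order at $\bo$ near $x_0$, where $f$ is smooth and $f|_{\bo}=0$.

\begin{lemma}\label{lemma_jet}
Under the assumptions of Theorem~\ref{thm_local}, $f$ vanishes to infinite order at $\bo$ near $x_0$. Instead of the equality of the mean curvatures, one may assume that $\hat T(v,v)=T(v,v)$ for all null $v\in T\bo$.
\end{lemma}

\begin{proof}
Let $x^n$ be the distance to $\bo$ in the metric $g$. Recall that
\begin{equation}\label{conf}
G(e^{2f}g)-G(g)=-(n-1)\big(\nabla^2f-(\Box f)g\big)+O(|\d f|^2).
\end{equation}
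The mean curvatures differ by $\pm n\,\partial_nf$. For null $v\in T\bo$, the two values of $T(v,v)$ differ by $-(n-1)(\partial_nf)\nabla^2x^n(v,v)$. Hence either assumption gives $\partial_nf=0$ on $\bo$.

Suppose that $f=(x^n)^kf_k(x')+O((x^n)^{k+1})$ with $k\ge2$. Choose the frames so that $\hat e_a=e^{-f}e_a$ to infinite order. With $\zeta=\d x^n$, equations \eqref{B} and \eqref{conf} give
\[
Bm=-(n-1)k(k-1)f_k\,(x^n)^{k-2}\big(\zeta\otimes\zeta-\langle\zeta,\zeta\rangle g_0\big)+O((x^n)^{k-1}).
\]
Since $B$ is injective, $m=O((x^n)^{k-2})$. Divide by $(x^n)^{k-2}$ and let $x^n\to0$. Lemma~\ref{lemma_alg} gives $f_k=0$, and we conclude by induction.
\end{proof}

\subsection{Reduction to a uniqueness statement}
Both theorems will follow from the next proposition.

\begin{proposition}\label{prop}
Let $g$ and $\hat g$ be smooth Lorentzian metrics near $x_0\in\R^{1+n}$. Let $M$ be a closed region with a timelike boundary through $x_0$, strictly null-convex there. Assume that $\hat g=g$ outside $M$, and that both metrics solve \eqref{E} in $M$ with the same matter model. Assume also that
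\begin{itemize}
\item[(S)] if a null $g$-geodesic segment is close enough to $x_0$ and has its endpoints outside $M$, then the short $\hat g$-geodesic joining these endpoints is null.
\end{itemize}
Then $g=\Psi^*\hat g$ near $x_0$, for a local diffeomorphism $\Psi$ equal to the identity outside $M$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_local}, assuming Proposition~\ref{prop}]
By Lemma~\ref{lemma_jet}, we may assume that $\hat g-g$ vanishes to infinite order at $\bo$. Extend $g$ smoothly across $\bo$, and set $\hat g=g$ outside $M$. Let $\gamma$ be a segment as in (S). If it misses the interior of $M$, it is a null $\hat g$-geodesic too. Otherwise $F\circ\gamma$ has a critical point, so $\gamma$ is nearly tangent to $\bo$, and by convexity it crosses $\bo$ exactly twice. The $\hat g$-geodesic with the same initial data enters $M$ together with $\gamma$, and by convexity it stays near $x_0$ until it exits. Since $\hat{\mathcal S}=\mathcal S$, it exits at the same point and with the same velocity as $\gamma$. It therefore passes through the other endpoint of $\gamma$, and (S) holds.
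\end{proof}

\subsection{The equations for the differences}\label{sec_diff}
Until the end of section~\ref{sec_local}, we work under the assumptions of Proposition~\ref{prop}. Choose coordinates with $x_0=0$ and $M=\{x^n\ge0\}$. For small $a>0$, the hypersurface $\Sigma=\{x^n=-a|x'|^2\}$ is timelike and strictly null-convex at $0$. Introduce normal coordinates $x=(y,r)$ based on $\Sigma$ for each metric, with $r$ increasing toward $M$, and identify points with the same coordinates. The normal geodesics cross $\bo$ once, and up to that crossing they are the same for both metrics. The identification is therefore the identity outside $M$. After it,
\[
g=g_{\alpha\beta}\,\d y^\alpha\d y^\beta+\d r^2,\qquad \hat g=\hat g_{\alpha\beta}\,\d y^\alpha\d y^\beta+\d r^2,
\]
and $h:=\hat g-g$ is supported in $M\subset\{r\ge c|y|^2\}$. We will prove that $h=0$ near $0$.

Greek indices run from $0$ to $n-1$, and the index $n$ refers to $r$. We arrange that $g(0)=g_0$, and write $g'=(g_{\alpha\beta})$. Convexity means that
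\begin{equation}\label{kappa}
\kappa:=\tfrac12\Gamma^n_{\alpha\beta}(0)v^\alpha v^\beta=-\tfrac14\partial_rg_{\alpha\beta}(0)v^\alpha v^\beta>0\quad\text{for null }0\ne v\in T_0\Sigma .
\end{equation}

Take an orthonormal frame on $\Sigma$ with $e_n=\partial_r$ and $e_a(0)=\partial_a$. Transport it along the $r$-lines in parallel, with respect to $g$ and to $\hat g$. Let $\theta^a_i$ and $\varpi_i{}^a{}_b$ be the coordinate components of the dual coframe and of the connection forms, and let $R$ be the frame components of the curvature tensor. Set
\[
\Theta=(\delta\theta,\delta\varpi),\qquad K=\delta R .
\]
These vanish outside $M$, and
\begin{equation}\label{rel}
h=\DD^0(\delta\theta),\qquad \delta\varpi=\DD^1(\delta\theta),\qquad K=\DD^1(\Theta).
\end{equation}
In $M$ we have $m=\DD^0(K)$, because $B$ is injective. Thus $m$ extends smoothly by zero. We extend smoothly across $\bo$ all the coefficients in the equations below. We write $\uu=u^ae_a$ for the velocity viewed as a first order operator, and $\Box$ for the scalar wave operator of $g$, acting on each component.

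\begin{lemma}\label{lemma_sys}
There are a vector valued $\psi$ and a scalar $\varrho$, with $(\psi,\varrho)=\DD^0(m)$ and $m=\DD^0(\psi,\varrho)$, such that near $0$
\begin{align}
\partial_r\Theta&=\DD^0(\Theta,K),\label{s1}\\
\Box K&=\DD^1(\Theta,K)+\DD^2(\psi,\varrho),\label{s2}\\
A^i\partial_i\psi&=\DD^0(\psi,\Theta),\label{s3}\\
\uu\varrho&=\DD^1(\psi)+\DD^0(\varrho,\Theta).\label{s4}
\end{align}
The matrices $A^i(x)$ are real and symmetric, and $A^i(0)\zeta_i$ is positive definite for every causal covector $\zeta$ with $\zeta_0>0$. Moreover,
\begin{equation}\label{s5}
\delta\theta=\vartheta+\DD^0(h),\quad\text{where}\quad \partial_r\vartheta=\DD^0(\vartheta,h).
\end{equation}
\end{lemma}

\begin{proof}
Since $\varpi(\partial_r)=0$, the structure equations give $\partial_r\theta^a_i=\varpi_i{}^a{}_n$ and $\partial_r\varpi_i{}^a{}_b=R^a{}_{bnc}\theta^c_i$. This implies \eqref{s1}. The first of these equations also reads $\partial_r\theta=\frac12\theta g^{-1}\partial_rg$, which gives \eqref{s5} with $\vartheta=\delta\theta-\frac12\hat\theta\hat g^{-1}h$.

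By the Bianchi identities, $\nabla^a\nabla_aR$ is a sum of second covariant derivatives of $\Ric$ and of terms quadratic in $R$. Written in the frame, this equation has coefficients that depend smoothly on $\theta$, $\varpi$ and their first derivatives. Subtract it from the same equation for $\hat g$, and use $\delta\Ric=\DD^0(m)$. This gives \eqref{s2}.

In case (F), the matter equations are
\[
\frac{u(p)}{c^2(\rho+p)}+\Div u=0,\qquad (\rho+p)\nabla_uu+\nabla p+u(p)u=0,\qquad u(\rho)-c^{-2}u(p)=0 .
\]
Pair them with $\dot p$, $\dot u$ and $\dot\rho-c^{-2}\dot p$, respectively, where $(\dot p,\dot\rho,\dot u)$ is a variation of the state, so that $\dot u\perp u$. We get a symmetric system for $(p,\rho,u^1,\dots,u^n)$, whose principal symbol is the quadratic form
\[
\zeta(u)\Big(\frac{\dot p^2}{c^2(\rho+p)}+(\rho+p)\langle\dot u,\dot u\rangle+(\dot\rho-c^{-2}\dot p)^2\Big)+2\dot p\,\zeta(\dot u).
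\]
If $\zeta$ is causal and $\zeta(u)>0$, then $|\zeta(\dot u)|\le\zeta(u)\langle\dot u,\dot u\rangle^{1/2}$, and this form is positive definite because $c<1$. The two states agree at $0$, since $m(0)=0$. Subtracting the two systems, we get \eqref{s3} for $\psi=\delta(p,\rho,u^1,\dots,u^n)$. We set $\varrho=0$.

In case (D), set $\psi=q=\hat\rho(\hat u-u)$ and $\varrho=\delta\rho$. The two geodesic equations give $\hat\uu(\hat u-u)=\DD^0(\hat u-u,\Theta)$. Multiply this by $\hat\rho$, and use $\hat\uu\hat\rho=-\hat\rho\Div_{\hat g}\hat u$. We obtain $\hat\uu q=\DD^0(q,\Theta)$, which is \eqref{s3}. Finally, $\delta(\rho u)=q+\varrho u$, and \eqref{s4} is the difference of the two equations $\Div(\rho u)=0$.
\end{proof}

\subsection{Operators with a large parameter}\label{sec_calc}
Let $\zeta=(\eta,\xi)$ be dual to $(y,r)$, let $D=-i\partial$, and let $D'=D_y$. For $\tau\gg1$ set
\[
\lambda=(\tau^2+|\zeta|^2)^{1/2},\qquad \|v\|_s=\|\lambda(D)^sv\|_{L^2},\qquad P_\tau=e^{-\tau r}Pe^{\tau r},\qquad Z=D_r-i\tau .
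\]
Here $P$ is a differential operator, and $|\cdot|$ is the Euclidean norm. Note that $\tau\|v\|_s\le\|v\|_{s+1}$ and $\tau\|v\|_s\le\|Zv\|_s$.

We also use the rescaled frequency $\tz=(\te,\tx)=(\tau^{-1/2}\eta,\tau^{-1}\xi)$. Write $\langle\tz\rangle=(1+|\tz|^2)^{1/2}$. Let $S^k$ be the class of symbols with
\[
|\partial_x^\beta\partial_{\tz}^{\beta'}a(x,\tz;\tau)|\le C_{\beta\beta'}\langle\tz\rangle^{k-|\beta'|}
\]
uniformly in $\tau$. In the variables $(\tau^{1/2}y,\tau r)$ these are standard symbols, and each derivative in the base variables gains a factor $\tau^{-1/2}$. The usual calculus \cite[\S18.1]{H} therefore applies, with each term of an asymptotic expansion gaining $\tau^{-1/2}\langle\tz\rangle^{-1}$. This includes pseudolocality, the passage between left and right symbols, and microlocal left parametrices for uniformly injective matrix symbols. The remainders lie in $\tau^{-\infty}S^{-\infty}$, so they are uniformly bounded from $\|\cdot\|_{-k}$ to $\|\cdot\|_k$ for all $k$.

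A \emph{cutoff} is a function $\chi(\tz)\in S^0$; we use the same letter for the Fourier multiplier. Since $\tau^{1/2}\langle\tz\rangle\ge c\lambda^{1/2}$, each $\zeta$-derivative of a symbol gains $\lambda^{-1/2}$. Hence operators with symbols in $S^0$ are uniformly bounded in every norm $\|\cdot\|_s$. Also, if $b\in C_0^\infty$ and $\chi'=1$ near $\supp\chi$, including at infinity, then
\begin{equation}\label{comm}
\|[\lambda^s\chi,b]v\|_0\le C\|\chi'v\|_{s-1/2}+C_k\|v\|_{-k}\quad\text{for every }k.
\end{equation}

\section{Local rigidity}\label{sec_local}

This section contains the proof of Proposition~\ref{prop}. We denote by $U$ a ball centered at $0$, which is shrunk finitely many times. For constants $\eps>0$ and $L\ge1$, chosen in Step~1, define the \emph{visible sets}
\[
\V_t=\big\{|\te|\le tL\langle\tx\rangle\big\}\cup\big\{\langle\eta,\eta\rangle\ge\eps|\eta|^2/t\big\},\qquad 1\le t\le2 .
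\]
If $t<t'$, there is a cutoff equal to $1$ on $\V_t$ and supported in $\V_{t'}$. Outside $\V_1$ we have
\begin{equation}\label{invis}
\langle\eta,\eta\rangle<\eps|\eta|^2,\qquad |\xi-i\tau|<L^{-1}\tau^{1/2}|\eta| .
\end{equation}
Let $\vis{v}_s$ be the norm $\|\cdot\|_s$ of the part of $v$ with frequencies in $\V_1$.

\subsection{Step 1: estimates outside the visible set}

\begin{lemma}\label{lemma_inv}
One can choose $\eps$, $L$ and $U$ so that the following holds. For $v\in C_0^\infty(U)$, $k=0,1,2$, large $\tau$, and $P=A^iD_i$ or $P=-i\uu$,
\begin{align}
\|v\|_{k+1}&\le C\tau^{-1/2}\|ZP_\tau v\|_k+C\tau^{1/2}\vis{v}_{k+1},\label{i1}\\
\|v\|_1&\le C\tau^{-1/2}\|\Box_\tau v\|_0+C\vis{v}_1,\label{i2}\\
\|v\|_2&\le C\|\uu_\tau v\|_1+C\|\Box_\tau v\|_0+C\vis{v}_2 .\label{i3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{kappa}, the form $\partial_rg^{\alpha\beta}(0)\eta_\alpha\eta_\beta$ is positive on null covectors. By this and Lemma~\ref{lemma_sys}, there are $b,c,\eps>0$ such that, at $x=0$ and for $\langle\eta,\eta\rangle\le\eps|\eta|^2$,
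\begin{equation}\label{pos}
\eta_0A^\alpha\eta_\alpha\ge c|\eta|^2,\qquad \eta_0\,\eta(u)\ge c|\eta|^2,\qquad \partial_rg^{\alpha\beta}\eta_\alpha\eta_\beta-b\langle\eta,\eta\rangle\ge c|\eta|^2 .
\end{equation}
Indeed, for large $b$ these inequalities hold on the causal cone, hence on a slightly wider one.

\emph{Proof of \eqref{i1}.} The operator $-i\uu$ is a special case of $A^iD_i$. We have $P_\tau=A^\alpha D_\alpha+A^nZ$. Since the $A^i$ are symmetric, integration by parts shows that
\[
|\operatorname{Im}(A^\alpha D_\alpha v,D_rD_0v)|+|\operatorname{Im}(A^nZv,D_0Zv)|\le C_0\|v\|_1^2,
\]
where $C_0$ depends only on the $C^1$ norm of the coefficients on a fixed ball. Taking the imaginary part of $(P_\tau v,ZD_0v)$, and using $\|Z^*F\|_0=\|ZF\|_0$, we get
\[
\tau\operatorname{Re}(A^\alpha D_\alpha v,D_0v)\le\|ZP_\tau v\|_0\|D'v\|_0+C_0\|v\|_1^2 .
\]
Freeze the coefficients at $0$ on the left. For small $U$, \eqref{pos} and Plancherel's theorem bound the left side from below by $\frac c2\tau\|D'v\|_0^2-C\tau\vis{v}_1^2$. By \eqref{invis},
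\begin{equation}\label{norm}
\|v\|_1^2\le(1+\tau/L^2)\|D'v\|_0^2+\vis{v}_1^2 .
\end{equation}
Fix $L$ with $C_0/L^2<c/4$. Then $\tau\|D'v\|_0^2\le C\tau^{-1}\|ZP_\tau v\|_0^2+C\tau\vis{v}_1^2$, and \eqref{norm} gives \eqref{i1} for $k=0$. For $k=1,2$, apply this to $\tau^jD^\beta v$ with $j+|\beta|=k$. The commutators contribute $C\tau^{-1/2}\|v\|_{k+1}$, which is absorbed.

\emph{Proof of \eqref{i2}.} This is the classical Carleman computation \cite[Chapter~28]{H}. Up to first order terms, which will be absorbed, $-\Box_\tau$ equals $P_1-2\tau\partial_r$, where $P_1=D_r^2+D_\alpha g^{\alpha\beta}D_\beta-\tau^2$. We have
\[
\|(P_1-2\tau\partial_r)v\|_0^2=\|P_1v\|_0^2+4\tau^2\|D_rv\|_0^2+2\tau(\partial_rg^{\alpha\beta}D_\alpha v,D_\beta v).
\]
By \eqref{pos}, for small $U$ the last inner product is at least
\[
\tfrac c2\|D'v\|_0^2+b\big((P_1v,v)-\|D_rv\|_0^2+\tau^2\|v\|_0^2\big)-C\vis{v}_1^2 .
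\]
Since $2b\tau|(P_1v,v)|\le\|P_1v\|_0^2+b^2\tau^2\|v\|_0^2$, the whole expression is at least $c'\tau\|v\|_1^2-C\tau\vis{v}_1^2$.

\emph{Proof of \eqref{i3}.} Consider $\zeta=(\eta,z)\ne0$ with $z$ complex, $\eta$ real, and $\langle\eta,\eta\rangle\le\eps|\eta|^2$. We claim that $\zeta(u)$ and $\langle\zeta,\zeta\rangle$ do not both vanish at $x=0$. This is clear if $\eta=0$. If $\eta\ne0$, then $\eta(u)\ne0$, so $\zeta(u)=0$ forces $z$ to be real. But a real covector annihilating $u$ is spacelike. By homogeneity, the principal symbols of $\uu_\tau$ and $\Box_\tau$ at $x=0$ are jointly elliptic outside $\V_1$. Freezing the coefficients gives \eqref{i3}.
\end{proof}

The constants $\eps$ and $L$ are now fixed.

\subsection{Step 2: the errors are quadratic}
For $x$ near $0$, $\omega\in S^{n-2}$ and small $\ell$, let $\gamma=\gamma_{x,\omega,\ell}$ be the null $g$-geodesic with
\[
\gamma(0)=x,\qquad \dot\gamma(0)=e_0+(1-\ell^2)^{1/2}\sum_{j=1}^{n-1}\omega^je_j+\ell e_n .
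\]
We write $v=v(\omega)=(1,\omega)\in T_0\Sigma$, and $\kappa=\kappa(\omega)$ as in \eqref{kappa}. Then
\begin{equation}\label{ray}
r(\gamma(s))-r(x)=\ell s+s^2k(x,\omega,\ell,s),\qquad k(0,\omega,0,0)=-\kappa<0,
\end{equation}
with $k$ smooth. We use the range
\[
|s|\le s_0,\qquad \ell=\tau^{-1/2}\nu,\quad|\nu|<4L,\qquad x\in\supp\chi_1 .
\]
Here $s_0$ is small, and it is fixed in Step~3. The function $\chi_1\in C_0^\infty$ equals $1$ near $0$, and its support is small compared to $s_0^2$. For small $U$ and large $\tau$, \eqref{ray} gives
\begin{equation}\label{ray2}
r(\gamma(s))\le r(x)+C/\tau,\qquad\text{and}\qquad \gamma(s)\notin M\cup U\quad\text{for }|s|\ge s_0/2 .
\end{equation}

\begin{lemma}\label{lemma_quad}
For these geodesics, $\big|\int_{-s_0}^{s_0}h(\dot\gamma,\dot\gamma)\,\d s\big|\le C\sup_\gamma(|h|+|\partial h|)^2$.
\end{lemma}

\begin{proof}
Let $\hat\gamma$ be the short $\hat g$-geodesic with the same endpoints, parameterized by $[-s_0,s_0]$. It is null by (S). The difference $z=\gamma-\hat\gamma$ vanishes at the endpoints, and
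\[
|\ddot z|\le C(|z|+|\dot z|)+C\sup\nolimits_\gamma(|h|+|\partial h|).
\]
For small $s_0$, it follows that $\|z\|_{C^1}\le C\sup_\gamma(|h|+|\partial h|)$. The energy functional of $\hat g$ vanishes at $\hat\gamma$, together with its first variation. Its value at $\gamma$, which is the integral in the lemma, is therefore $O(\|z\|_{C^1}^2)$.
\end{proof}

Once $U$ has been fixed, choose $r_0>0$ with $M\cap\{r\le2r_0\}\subset U$. None of the conditions on $U$ will involve $r_0$. Let $\chi_0(r)$ be smooth, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. Set
\[
Q(\tau)=\|e^{-\tau r}\chi_0h\|_{L^2}+e^{-\tau r_0/2},\qquad E=Q(2\tau/3)^{3/2}\ge e^{-\tau r_0/2}.
\]
The remaining steps prove that $Q(\tau)\le C\tau^NE$. The exponent $N$ may change from line to line.

The Gagliardo--Nirenberg inequality on a ball of radius $1/\tau$, rescaled to the unit ball, gives
\begin{equation}\label{GN}
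|\partial^\beta F(x)|\le C\tau^N\|F\|^\mu_{L^2(B(x,1/\tau))},\qquad 0<\mu<1,
\end{equation}
uniformly for $F$ in a bounded subset of $C^\infty$. Put $X(x)=e^{2\tau r/3}Q(2\tau/3)$, so that $X^{3/2}=e^{\tau r}E$, and $X\ge1$ for $r\ge r_0/2$. Applying \eqref{GN} to $\chi_0h$, we get
\begin{equation}\label{hX}
|\partial^\beta h|\le C\tau^NX^\mu\quad\text{for all }\beta\text{ and }0<\mu<1 .
\end{equation}
This has two consequences. First, let $G'$ be the linearization of $G$ at $g$. The remainder $G(\hat g)-G(g)-G'h$ and all its derivatives are pointwise quadratic in the derivatives of $h$. With $\mu=3/4$, we get for every $s$
\begin{equation}\label{data1}
\big\|e^{-\tau r}\chi_0\big(G(\hat g)-G(g)-G'h\big)\big\|_s\le C\tau^NE .
\end{equation}
Second, for $b\in C_0^\infty(S^{n-2}\times(-4L,4L))$, let
\[
F_b(x)=\chi_1(x)\int b(\omega,\nu)\int_{-s_0}^{s_0}(\chi_0h)(\dot\gamma,\dot\gamma)\,\d s\,\d\nu\,\d\omega .
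\]
These functions are bounded in $C_0^\infty$, uniformly in $\tau$. Lemma~\ref{lemma_quad}, \eqref{ray2} and \eqref{hX} give $|F_b|\le C\tau^NX^{2\mu}$ for $r\le r_0/2$, and this bound is trivial for $r\ge r_0/2$. Apply \eqref{GN} to $F_b$, and take $2\mu^2=3/2$. We get for every $s$
\begin{equation}\label{data2}
\|e^{-\tau r}F_b\|_s\le C\tau^NE .
\end{equation}

\emph{In Steps 3--5, the letters $h,\vartheta,m,\Theta,K,\psi,\varrho$ denote the former unknowns multiplied by $e^{-\tau r}\chi_0(r)$.} They belong to $C_0^\infty(U)$. Set $w=(\Theta,K,\psi,\varrho)$. We write $\E$ for any quantity bounded, for large $\tau$, by
\[
C\tau^NE+C\|w\|_{-1}.
\]
A function $v$ is \emph{negligible} if $\|v\|_s\le\E$ for every $s$. It is \emph{negligible on $\V$} if $\chi v$ is negligible for each cutoff $\chi$ supported in some $\V_t$, $t<2$. The remainders of the calculus map $w$ to negligible functions. Consequently, for functions obtained from $w$ by the calculus, both properties are preserved by differential operators and by multiplication by powers of $\tau$. The terms containing derivatives of $\chi_0$ are negligible. Thus the equations of section~\ref{sec_diff} hold for the new unknowns modulo negligible terms, with each operator $P$ replaced by $P_\tau$.

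\subsection{Step 3: what the light rays determine}
Let $(\d^sY)_{ij}=\frac12(\nabla_iY_j+\nabla_jY_i)$.

\begin{lemma}\label{lemma_vis}
There are a covector field $Y$ and a function $f$, supported in $U$ and obtained from $h$ by operators of the calculus and powers of $\tau$, such that $h-\d^s_\tau Y-fg$ is negligible on $\V$.
\end{lemma}

\begin{proof}
We rescale symmetric tensors and covectors as follows:
\[
W_{\alpha\beta}=h_{\alpha\beta},\quad W_{\alpha n}=\tau^{-1/2}h_{\alpha n},\quad W_{nn}=\tau^{-1}h_{nn},\qquad \tilde Y_\alpha=\tau^{1/2}Y_\alpha,\quad\tilde Y_n=Y_n .
\]
With $V=(\dot\gamma^\alpha,\tau^{1/2}\dot\gamma^n)$, we have $h(\dot\gamma,\dot\gamma)=W(V,V)$. Let $\chi_2\in C_0^\infty(-s_0,s_0)$ equal $1$ on $[-s_0/2,s_0/2]$. Put $s=\tau^{-1/2}\sigma$, and define
\[
\mathcal L_bW(x)=\chi_1(x)\int b(\omega,\nu)\chi_2(s)\,e^{\tau(r(\gamma(s))-r(x))}\,W_{ij}(\gamma(s))V^iV^j\,\d\sigma\,\d\nu\,\d\omega .
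\]
For the rescaled version $W$ of our $h$, we have $\mathcal L_bW=\tau^{1/2}e^{-\tau r}F_b$, which is negligible by \eqref{data2}.

Let $\mathcal P(\tilde Y,f)$ be the rescaled version of $\d^s_\tau Y+fg$. If $Y$ is supported in $U$, then $\mathcal L_b\mathcal P(\tilde Y,f)=0$. Indeed, $g(\dot\gamma,\dot\gamma)=0$, the term with $Y$ is a total derivative along $\gamma$, and \eqref{ray2} applies. A direct computation shows that the symbol of $\mathcal P$ is
\begin{equation}\label{Psym}
z\odot\tilde Y-\Gamma^n_{\alpha\beta}\tilde Y_n+fg',\qquad z=(i\te,1+i\tx),
\end{equation}
up to zeroth order terms of size $O(\tau^{-1/2})$. The last two terms in \eqref{Psym} have tangential components only.

\emph{(a) The symbol of $\mathcal L_b$.} For fixed $(\omega,\nu,\sigma)$, the map $x\mapsto x'=\gamma(s)$ is a diffeomorphism close to the identity. Changing variables, we find that the Fourier transform of $\mathcal L_bW$ is $\int e^{-ix'\cdot\zeta}\,l_b(x',\tz)W(x')\,\d x'$, where
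\begin{equation}\label{lb}
l_b(x',\tz)W=\int b\,\chi_2(s)\,J\,e^{\sigma\Xi^n}e^{i\sigma\Xi\cdot\tz}\,W(V,V)\,\d\sigma\,\d\nu\,\d\omega .
\end{equation}
Here $J=\chi_1(x)|\det\partial x/\partial x'|$ and $x'-x=(\tau^{-1/2}\sigma\Xi^\alpha,\tau^{-1}\sigma\Xi^n)$. By \eqref{ray},
\[
\Xi^n=\nu+\sigma k,\qquad V^n=\nu+\sigma k_1 .
\]
The quantities $J$, $\Xi^\alpha$, $V^\alpha$, $k$, $k_1$ are smooth functions of $(x',\omega,\ell,s)$. At $x'=0$, $\ell=s=0$, they equal $1$, $v^\alpha$, $v^\alpha$, $-\kappa$, $-2\kappa$, respectively. In particular, $e^{\sigma\Xi^n}\le Ce^{-c\sigma^2}$.

We claim that for small $s_0$ and large $\tau$,
\begin{equation}\label{nondeg}
|\partial_\sigma(\sigma\Xi\cdot\tz)|+|\nabla_{\omega,\nu}\Xi\cdot\tz|\ge c|\tz|/\langle\sigma\rangle\quad\text{for large }\tz\in\V_2 .
\end{equation}
Since $\ell=\tau^{-1/2}\nu$, we have
\[
|\partial_\nu\Xi\cdot\tz|\ge\tfrac12|\tx|-C\tau^{-1/2}|\te| .
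\]
This proves \eqref{nondeg} when $|\te|\le2L\langle\tx\rangle$. On the rest of $\V_2$, $\eta$ is uniformly spacelike. The quantities $v\cdot\eta$ and $\nabla_\omega v\cdot\eta$ vanish simultaneously only for null $\eta$. Hence
\[
|\partial_\sigma(\sigma\Xi\cdot\tz)|+|\nabla_\omega\Xi\cdot\tz|\ge c|\te|-C_1\langle\sigma\rangle|\tx|,
\]
with $c$ and $C_1$ independent of small $s_0$. Add to this the previous inequality multiplied by $2(C_1+1)\langle\sigma\rangle$. Since $\tau^{-1/2}\langle\sigma\rangle\le2s_0$, we obtain \eqref{nondeg}.

Split the integral \eqref{lb} by a smooth function of $\langle\sigma\rangle\partial_\sigma(\sigma\Xi\cdot\tz)/|\tz|$. In the first part, the first term in \eqref{nondeg} is bounded below by a multiple of the right side; in the second part, the second term is. In the first part we integrate by parts in $\sigma$, and get $O(|\tz|^{-\infty})$. In the second part we integrate by parts in $(\omega,\nu)$, which gains any power of $\langle\sigma|\tz|\rangle^{-1}$. All these operations cost only powers of $\langle\sigma\rangle$, which the Gaussian absorbs. The integral in $\sigma$ is then $O(|\tz|^{-1})$. Up to powers of $\langle\sigma\rangle$, an $x'$-derivative of the integrand costs $\langle\sigma|\tz|\rangle$, and a $\tz$-derivative costs $\langle\sigma|\tz|\rangle/|\tz|$. Therefore $l_b$ satisfies the estimates of $S^{-1}$ on $\V_2$. For each cutoff $\chi$ supported in $\V_2$, the operator $\chi\mathcal L_b$ belongs to the calculus, and its right symbol is $\chi l_b$.

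\emph{(b) The limiting symbols.} Let $\tau\to\infty$ and $x'\to0$, and let $\tz\in\V_2$ converge in the radial compactification. If the limit of $\tz$ is finite, dominated convergence shows that $l_bW$ tends to
\begin{equation}\label{fin}
\int b\,e^{(1+i\tx)(\nu\sigma-\kappa\sigma^2)+i\sigma v\cdot\te}\,W(V_0,V_0)\,\d\sigma\,\d\nu\,\d\omega,\qquad V_0=(v,\nu-2\kappa\sigma).
\end{equation}
If $|\tz|\to\infty$ and $\tz/|\tz|\to\zeta^\infty=(\eta^\infty,\xi^\infty)$, substitute $\sigma=t/|\tz|$ in the second part of the integral. After the integration in $(\omega,\nu)$, the integrand is dominated by $C\langle t\rangle^{-2}$. Hence $\langle\tz\rangle l_bW$ tends to
\begin{equation}\label{inf}
2\pi\int b\,\delta_0(V_\infty\cdot\zeta^\infty)\,W(V_\infty,V_\infty)\,\d\nu\,\d\omega,\qquad V_\infty=(v,\nu),
\end{equation}
where $\delta_0$ is the Dirac measure. The gradient of $V_\infty\cdot\zeta^\infty$ in $(\omega,\nu)$ is non-zero on the zero set of this function, by \eqref{nondeg}.

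Let $\mathcal P_0$ be $\mathcal P$ composed with the multiplier $\langle\tz\rangle^{-1}$ acting on $\tilde Y$, so that $\mathcal P_0$ has order zero. At a finite point its limiting symbol is given by \eqref{Psym}, up to that factor. It is injective, as one sees by looking in turn at the $nn$, $\alpha n$ and $\alpha\beta$ components. At infinity the limiting symbol is $i\zeta^\infty\odot\tilde Y+fg'$. This is also injective, because $g'$ has rank $n\ge3$.

\emph{(c) The common kernel of the limiting symbols, over all $b$, is the range of the limiting symbol of $\mathcal P_0$.} The range lies in the kernel. This is clear for \eqref{inf}. In \eqref{fin}, the integrand for $W$ of the form \eqref{Psym} is a total derivative in $\sigma$.

For the converse, recall that a quadratic form on a Lorentzian space is a multiple of the metric if it vanishes on the light cone. In dimensions three and higher, an open part of the cone is enough, by analyticity. Let $W$ be in the common kernel.

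At a finite point, $z_n\ne0$. Subtracting an element of the range, we may assume that $W_{in}=0$ for all $i$. Then $W(V_0,V_0)=W(v,v)$, and the Gaussian integral in \eqref{fin} does not vanish. Thus $W(v,v)=0$ for all $\omega$, and $W$ is a multiple of $g'$.

At infinity, $W(V_\infty,V_\infty)=0$ whenever $V_\infty\cdot\zeta^\infty=0$ and $|\nu|<4L$. If $\xi^\infty\ne0$, we may again assume that $W_{in}=0$. Then $W(v,v)=0$ on the set where $|v\cdot\eta^\infty|<4L|\xi^\infty|$. This set is open, and it is non-empty by the definition of $\V_2$. So $W$ is a multiple of $g'$.

If $\xi^\infty=0$, then $\eta^\infty$ is spacelike. Its kernel in $T_0\Sigma$ is a Lorentzian space of dimension $n-1\ge2$, spanned by null vectors $v$. For those $v$ the variable $\nu$ is free, so $W_{nn}=0$, $W_{\alpha n}v^\alpha=0$ and $W_{\alpha\beta}v^\alpha v^\beta=0$. It follows that $W_{\alpha n}$ is a multiple of $\eta^\infty_\alpha$, and that $W_{\alpha\beta}$ is a multiple of $g'$ on the kernel of $\eta^\infty$. Thus $W=i\zeta^\infty\odot\tilde Y+fg'$ for some $\tilde Y$ and $f$.

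\emph{(d) Conclusion.} By (c), at each point of the compactified $\V_2$, finitely many of the limits of $\langle\tz\rangle l_b$ are jointly injective with the limiting symbol of $\mathcal P_0^*$. By compactness, we can choose finitely many $b$, and shrink $U$, so that the symbols $\langle\tz\rangle l_b$ and the symbol of $\mathcal P_0^*$ are jointly and uniformly injective on $U\times\V_2$ for large $\tau$. By (b), we may also assume that $\mathcal P_0^*\mathcal P_0$ is elliptic over $U$.

Apply a parametrix of $\mathcal P_0^*\mathcal P_0$ to $\mathcal P_0^*W$, and then apply $\langle\tz\rangle^{-1}$ to the covector part. Multiply the result by a function in $C_0^\infty(U)$ equal to $1$ near $M\cap\{r\le2r_0\}$. This defines $(\tilde Y,f)$. Set $W'=W-\mathcal P(\tilde Y,f)$. Then $\mathcal P_0^*W'$ is negligible, by construction and pseudolocality, and so is $\mathcal L_bW'=\mathcal L_bW$. A microlocal left parametrix of this elliptic system shows that $W'$ is negligible on $\V$.
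\end{proof}

\subsection{Step 4: recovery of the conformal factor}

\begin{lemma}\label{lemma_w}
The function $w$ is negligible on $\V$.
\end{lemma}

\begin{proof}
Write $Y'=(Y_\alpha)$. The following equations hold modulo terms negligible on $\V$, with all differential operators conjugated by the weight:
\begin{gather}
iZY_n=-f,\qquad iZY_\alpha=-\partial_\alpha Y_n+\DD^0(Y'),\label{c1}\\
h=\DD^1(Y)+\DD^0(f),\qquad Z\vartheta=\DD^0(\vartheta,h),\label{c2}\\
G'_\tau(fg)-(Bm)_{ab}\theta^a\theta^b=\DD^1(Y)+\DD^0(h,\vartheta).\label{c3}
\end{gather}
Equations \eqref{c1} follow from Lemma~\ref{lemma_vis} and $h_{in}=0$. Equations \eqref{c2} follow from that lemma and \eqref{s5}. To get \eqref{c3}, subtract the two Einstein equations, and use \eqref{B}, \eqref{s5} and \eqref{data1}. Then insert Lemma~\ref{lemma_vis}, and note that $G'\d^sY$ is half of the Lie derivative of $G(g)$ along $Y$, hence of first order in $Y$.

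By \eqref{conf}, the principal symbol of the left side of \eqref{c3} at $x=0$ is
\begin{equation}\label{c4}
\tfrac{n-1}2f\big(\zeta_\tau\otimes\zeta_\tau-\langle\zeta_\tau,\zeta_\tau\rangle g_0\big)-B(0)m,\qquad\zeta_\tau=(\eta,\xi-i\tau).
\end{equation}
On the first of the two sets forming $\V_2$, we have $|\eta|\le2L\tau^{-1/2}\lambda$. Hence each limit of $\zeta_\tau/\lambda$, as $\tau\to\infty$ with $\tz\in\V_2$, is a unit covector whose tangential part is real, and is either zero or spacelike. It is not a complex multiple of a real causal covector, because the latter has a non-zero causal tangential part. By Lemma~\ref{lemma_alg} and compactness, the norm of \eqref{c4} is at least $c(\lambda^2|f|+|m|)$ on $\V_2$ for large $\tau$.

For a cutoff $\chi$ supported in some $\V_t$, $t<2$, set
\[
N_s(\chi)=\|\chi(f,Y_n)\|_{s+2}+\|\chi Y'\|_{s+1}+\|\chi(h,\vartheta,m)\|_s .
\]
For very negative $s$, we have $N_s(\chi)\le C\|w\|_{-1}$. Assume that $N_{s-1/2}\le\E$ for all such cutoffs, and apply $\chi$ to \eqref{c1}--\eqref{c3}. The operators $Z$ and $\partial_\alpha$ commute with $\chi$. By \eqref{comm}, all other commutators contribute $\E$ to the estimates below. From \eqref{c1},
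\[
\|\chi Y_n\|_{s+2}\le\tau^{-1}\|\chi f\|_{s+2}+\E,\qquad\|\chi Y'\|_{s+1}\le C\tau^{-1}\|\chi Y_n\|_{s+2}+\E .
\]
Together with \eqref{c2}, this gives
\[
\|\chi Y\|_{s+1}+\|\chi(h,\vartheta)\|_s\le C\tau^{-2}\|\chi f\|_{s+2}+\E .
\]
Now freeze the principal coefficients of \eqref{c3} at $0$. By \eqref{comm}, the resulting error is controlled by the oscillation of these coefficients on $U$. It is absorbed if $U$ is small, independently of $s$. The lower bound for \eqref{c4} yields
\[
\|\chi f\|_{s+2}+\|\chi m\|_s\le C\tau^{-1}\|\chi f\|_{s+2}+\E .
\]
Thus $N_s(\chi)\le\E$. By induction, $h$, $\vartheta$ and $m$ are negligible on $\V$. So is $w$, by \eqref{s5}, \eqref{rel} and Lemma~\ref{lemma_sys}.
\end{proof}

The ball $U$, and then $r_0$, are now fixed.

\subsection{Step 5: the weighted estimate}
By Lemma~\ref{lemma_w}, the terms $\vis{\cdot}$ in Lemma~\ref{lemma_inv} are bounded by $\E$ whenever $v$ is a differential expression in $w$. We estimate all the unknowns by $K$. From \eqref{s1},
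\[
\tau\|\Theta\|_2\le\|Z\Theta\|_2\le C\|K\|_2+\E .
\]
Apply \eqref{i1} with $k=2$ to \eqref{s3}. We get
\[
\|\psi\|_3\le C\tau^{-1/2}\big(\|\psi\|_3+\|Z\Theta\|_2+\|\Theta\|_2\big)+\E,\quad\text{hence}\quad\|\psi\|_3\le C\tau^{-1/2}\|K\|_2+\E .
\]
Apply \eqref{i1} with $k=1$ to \eqref{s4}. We get
\[
\|\varrho\|_2\le C\tau^{-1/2}\big(\|\psi\|_3+\|\varrho\|_2+\|\Theta\|_2\big)+\E,\quad\text{hence}\quad\|\varrho\|_2\le C\tau^{-1}\|K\|_2+\E .
\]
Equation \eqref{s2} now gives
\begin{equation}\label{f1}
\|\Box_\tau K\|_0\le C\tau^{-1}\|K\|_2+\E .
\end{equation}
Next, apply $\uu$ to \eqref{s2}, commute it with the other operators, and replace $\uu\varrho$ using \eqref{s4}. The result is
\[
\Box_\tau\uu_\tau K=\DD^2(\Theta,K,\varrho)+\DD^3(\psi),
\]
modulo negligible terms. The $L^2$ norm of the right side is at most $C\|K\|_2+\E$. By \eqref{i2},
\begin{equation}\label{f2}
\|\uu_\tau K\|_1\le C\tau^{-1/2}\|K\|_2+\E .
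\end{equation}
Inserting \eqref{f1} and \eqref{f2} into \eqref{i3}, we get $\|K\|_2\le\E$, and then $\|w\|_0\le\E$. Since $\|w\|_{-1}\le\tau^{-1}\|w\|_0$, this means that $\|w\|_0\le C\tau^NE$. As $h=\DD^0(w)$, we have proved that
\begin{equation}\label{iter}
Q(\tau)\le C\tau^NQ(2\tau/3)^{3/2}\quad\text{for all large }\tau .
\end{equation}

\subsection{Step 6: iteration}
We return to the unweighted tensor $h$. Let $\tau_j=(3/2)^j\tau_*$, and define $c_j$ by $Q(\tau_j)=e^{-\tau_jc_j}$. By \eqref{iter},
\[
c_{j+1}\ge c_j-C\frac{\log\tau_{j+1}}{\tau_{j+1}},\qquad\text{hence}\qquad c_j\ge c_0-C'\frac{\log\tau_*}{\tau_*}\quad\text{for all }j,
\]
with $C'$ independent of $\tau_*$. Since $h$ is smooth and vanishes for $r\le0$, we have $Q(\tau)=O(\tau^{-\infty})$. In other words, $\tau_*c_0/\log\tau_*\to\infty$ as $\tau_*\to\infty$. Fix $\tau_*$ so large that $c_j\ge c_*>0$ for all $j$. Then $\|e^{\tau_j(c_*-r)}\chi_0h\|_{L^2}\le1$ for all $j$, so $h=0$ for $r<\min(c_*,r_0)$. This proves Proposition~\ref{prop}, and with it Theorem~\ref{thm_local}. \qed

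\section{Global rigidity}

We use layer stripping, as in \cite{UV,SUV21}, with the changes needed in the absence of a distance function. Call a map from an open subset of $M$ to $\hat M$ \emph{admissible} if it is a local isometry of manifolds with boundary, and is the identity at the points of $\bo$. Its differential at such points is the identification of the tangent spaces fixed after Definition~\ref{def_S}.

\begin{lemma}\label{lemma_out}
Let $\varphi$ be as in Definition~\ref{def_fol}. Let $x$ be an interior point with $\varphi(x)>0$, and let $v\ne0$ be a null vector at $x$ with $\d\varphi(v)\ge0$. Then $\varphi$ increases strictly along $\gamma_{x,v}$, and this geodesic reaches $\bo$, transversally.
\end{lemma}

\begin{proof}
Every critical point of $\varphi\circ\gamma_{x,v}$ is a strict local minimum. So this function increases, and the geodesic stays in the compact set $\{\varphi\ge\varphi(x)\}$. Reparameterize the null geodesic flow by the length in an auxiliary Riemannian metric. If the geodesic never reaches $\bo$, the limit set of its orbit is non-empty, and it contains a null geodesic segment on which $\varphi$ is constant. This contradicts (b) in Definition~\ref{def_fol}. Transversality follows from the strict null-convexity of $\bo$.
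\end{proof}

\begin{lemma}\label{lemma_uniq}
Let $\Psi_1$ and $\Psi_2$ be admissible maps on convexly foliated sets $\Omega_1$ and $\Omega_2$. Then $\Psi_1(x_1)=\Psi_2(x_2)$ if and only if $x_1=x_2$.
\end{lemma}

\begin{proof}
It is enough to consider interior points. If $x_1=x_2$, choose a null $v$ with $\d\varphi_1(v)=0$ and $\d\varphi_2(v)\ge0$. The geodesic $\gamma_{x_1,v}$ reaches $\bo$ inside $\Omega_1\cap\Omega_2$. Its two images are geodesics with the same final point and velocity, so they coincide.

Conversely, let $\Psi_1(x_1)=\Psi_2(x_2)$. Choose null vectors $v_i$ at $x_i$ with $\d\Psi_1v_1=\d\Psi_2v_2$, $\d\varphi_1(v_1)=0$ and $\d\varphi_2(v_2)\ge0$. Each $\gamma_{x_i,v_i}$ reaches $\bo$ inside $\Omega_i$, and they are mapped to the same $\hat g$-geodesic. They therefore reach $\bo$ at the same time, at the same point and with the same velocity. Hence $x_1=x_2$.
\end{proof}

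\begin{proof}[Proof of Theorem~\ref{thm_global}]
By Lemma~\ref{lemma_uniq}, it suffices to construct an admissible map on a single set $\{\varphi>0\}$. The resulting maps will agree on the overlaps and define an injective local isometry of $\Omega$.

Let $t_*$ be the infimum of those $t>0$ for which $\{\varphi>t\}$ carries an admissible map. For large $t$ this set is empty, so $t_*$ is finite. By Lemma~\ref{lemma_uniq}, there is an injective admissible map $\Psi$ on $\Omega_*=\{\varphi>t_*\}$. Suppose that $t_*>0$. We first show that each $x$ with $\varphi(x)=t_*$ has a neighborhood $O_x$ with an admissible map $\Psi_x$ that agrees with $\Psi$ on $O_x\cap\Omega_*$.

If $x\in\bo$, Theorem~\ref{thm_local} provides $\Psi_x$. Given a point of $\Omega_*$ close to $x$, take a null geodesic through it tangent to the level set of $\varphi$. By the convexity of $\bo$, in one of its two directions it reaches $\bo$ near $x$, and it does so inside $\Omega_*$. As in Lemma~\ref{lemma_uniq}, the two maps agree at that point.

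Let now $x$ be an interior point. A null geodesic through $x$ tangent to the level set reaches $\bo\cap\Omega_*$ transversally in both directions. The same is then true for a nearby null geodesic $\gamma$ with $\gamma(0)=x$ and $\d\varphi(\dot\gamma(0))<0$. Let $z_-$ and $z_+$ be its entry and exit points. For $s<0$ it lies in $\Omega_*$. Since $\hat{\mathcal S}=\mathcal S$, the geodesic $\Psi\circ\gamma$, $s<0$, continues in $\hat M$ until it exits at $z_+$. In particular, it has a limit $\hat x$ at $s=0$. This is an interior point. Otherwise $\hat x=z_+=\Psi(z_+)$, and since $\Psi$ is an open embedding, we would get $x=z_+$.

Take $x_1=\gamma(s)$ with $s<0$ small, and set
\[
\Psi_0=\exp^{\hat g}_{\Psi(x_1)}\circ\,\d\Psi(x_1)\circ(\exp^g_{x_1})^{-1}.
\]
This is a diffeomorphism between neighborhoods of $x$ and $\hat x$. The function $\varphi$ decreases along the short geodesics from $x_1$ to the points near $x$. Hence $\Psi_0=\Psi$ on $\Omega_*$ near $x$. Thus $g$ and $\Psi_0^*\hat g$ agree outside the region $M'=\{\varphi\le t_*\}$, whose boundary is timelike and strictly null-convex.

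We verify (S) for $M'$. Let $\gamma$ be a short null $g$-geodesic near $x$, with endpoints outside $M'$, that meets the interior of $M'$. By Lemma~\ref{lemma_out}, it continues in both directions through $\Omega_*$ to $\bo$. Consider the $\hat g$-geodesic with the same entry data on $\bo$. It is the image of $\gamma$ until it enters $\Psi_0(M')$. By convexity it leaves that region near $\hat x$, and afterwards it is the $\Psi$-image of a $g$-geodesic $\gamma'$ that runs through $\Omega_*$ to $\bo$. Since $\hat{\mathcal S}=\mathcal S$, the geodesics $\gamma$ and $\gamma'$ have the same exit data. Tracing them back, we see that they leave $M'$ at the same point and with the same velocity. This proves (S). Proposition~\ref{prop} gives $\Psi_1$, equal to the identity outside $M'$, such that $\Psi_x=\Psi_0\circ\Psi_1$ is an isometry near $x$.

It remains to patch these maps. Cover the compact set $\{\varphi=t_*\}$ by finitely many open sets $O'_x\Subset O_x$. If $t<t_*$ is close enough to $t_*$, they cover $\{t<\varphi\le t_*\}$. From any point of this layer, a null geodesic uniformly transversal to the level sets reaches $\Omega_*\cup\bo$ after a distance that tends to zero as $t\to t_*$. So if the point lies in $O'_x\cap O'_{x'}$, the segment stays in $O_x\cap O_{x'}$. The maps $\Psi_x$ and $\Psi_{x'}$ have the same value and differential at the end of the segment, hence they agree at its beginning. We obtain an admissible map on $\{\varphi>t\}$, which contradicts the definition of $t_*$. Therefore $t_*=0$.

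Finally, let $\Omega=M$, and let $\hat\gamma$ be a null geodesic of $\hat M$ joining two boundary points. The $g$-geodesic with the same entry data also returns to $\bo$, because $\mathcal S$ and $\hat{\mathcal S}$ have the same domain. The map $\Psi$ takes it onto $\hat\gamma$. This proves the last statement of the theorem.
\end{proof}

\end{document}
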